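\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\su}{\mathsf u}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Rigorous derivation of Rayleigh's law of acoustic streaming\\ for barotropic viscous flow}
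\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the barotropic compressible Navier--Stokes system in a bounded three-dimensional container with no-slip walls. The Mach number $\eps$ is small, and the fluid is driven by a sound wave of period $O(\eps)$ and velocity $O(\eps^{-1/2})$. The flow then separates into a slow wave, fast acoustic waves and an oscillating wall layer, and the sound changes the slow wave at leading order. For all but countably many frequencies, and for rescaled amplitudes below a threshold independent of $\eps$, we prove that the solution stays smooth on every compact part of the lifespan of the limit flow. Its average over one period converges to the solution of the nonlinear streaming equations, which slips along the wall according to the law found by Rayleigh in 1884. The usual energy estimate allows perturbations to grow at the rate $\eps^{-1/2}$. We exclude this growth by combining an acoustic wave estimate with an energy weighted in the time frequency.
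\end{abstract}

\tableofcontents

\section{Introduction}

Sound sets a viscous fluid in a slow mean motion, called acoustic streaming. Rayleigh \cite{Ray} found that a standing wave with velocity $U(x)\cos\omega t$ along a wall drags the fluid just outside the viscous layer at the mean speed $-\frac{3}{4\omega}UU'$. This speed does not depend on the viscosity. It is the boundary condition with which streaming is computed in practice.

In this paper we derive this law from the compressible Navier--Stokes equations. Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary $\Gamma$ and inward unit normal $n$. We consider the dimensionless system
\begin{equation}\label{CNS}
\begin{gathered}
\partial_t\rho+\dv(\rho u)=0,\\
\rho(\partial_tu+u\cdot\nabla u)+\frac1{\eps^2}\nabla p(\rho)=\cL u+\rho\Big(\frac{a(t)}{\eps^{3/2}}\Re\big(e^{i\omega t/\eps}\nabla\varphi\big)+G\Big),\\
u|_\Gamma=0,\qquad (\rho,u)=(1,0)\ \text{ for }t\le0 .
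\end{gathered}
\end{equation}
Here $\cL=\mu\Delta+\mu'\nabla\dv$ with $\mu>0$ and $\mu'\ge0$, and we write $\nu=\mu+\mu'$. The pressure is smooth, with $p'>0$ and $p'(1)=1$. The sound is generated by a potential $\varphi\in C^\infty(\overline\Omega;\mathbb C)$ at a frequency $\omega>0$. The real amplitude $a(t)$ and the slow force $G(t,x)$ are smooth and vanish for $t\le0$. A linear $\varphi$ describes a rigid container that is shaken.

Let $0=\omega_0^2<\omega_1^2\le\cdots$ be the Neumann eigenvalues of $-\Delta$ in $\Omega$, with $\omega_j\ge0$. We assume throughout that
\begin{equation}\tag{NR}\label{NR}
k\omega\ne\omega_j\quad\text{and}\quad\omega\ne\omega_i+\omega_j\qquad\text{for all }k\ge1,\ i,j\ge0 .
\end{equation}
This excludes countably many frequencies. The shape of the sound wave is
\begin{equation}\label{Helm}
U=\nabla\Phi,\qquad \Delta\Phi+\omega^2\Phi=-i\omega\varphi,\qquad\partial_n\Phi|_\Gamma=0 .
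\end{equation}
We will show that, as $\eps\to0$, the mean flow is governed by
\begin{equation}\label{limit}
\begin{gathered}
\partial_t\su+\curl\su\times(\su+u_S)+\nabla\pi=\mu\Delta\su+F_E+G,\qquad\dv(\su+u_S)=0,\\
\su|_\Gamma=u_R,\qquad\su=0\ \text{ for }t\le0 .
\end{gathered}
\end{equation}
The Stokes drift, the Eckart force and the slip velocity are
\begin{gather}
u_S=-\frac{a^2}{2\omega}\Im(U^*\cdot\nabla U),\qquad F_E=-\frac{\nu a^2}{2\omega}\Im(\dv U^*\,\nabla\dv U),\label{drift}\\
u_R=-\frac{a^2}{4\omega}\Big\{\frac12\nabla_\Gamma|U|^2+\Re\Big[U\big((2+i)\dv_\Gamma U^*-2i\,\partial_nU_n^*\big)\Big]\Big\},\label{slip}
\end{gather}
where $^*$ is complex conjugation and $\partial_nU_n=n\cdot\partial_nU$. For a standing wave $U$ is real, so $u_S=F_E=0$ and \eqref{limit} is the incompressible Navier--Stokes system with a prescribed slip. If moreover the wall is flat and $U$ is one-dimensional, then \eqref{slip} is Rayleigh's law.

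\smallskip

The formal theory is classical, and none of the formulas \eqref{limit}--\eqref{slip} is new. Rayleigh's computation was extended to curved walls and general waves by Nyborg \cite{Nyb}; see also \cite{VB,BB}. The force $F_E$ is due to Eckart \cite{Eck}, and the vortex force $\curl\su\times u_S$ to Craik and Leibovich \cite{CL}. Stuart \cite{Stu} and Lighthill \cite{Lig} stressed that the inertia of the mean flow matters for intense waves. We refer to \cite{Ril} for a survey. All these derivations proceed by successive approximation. We know of no proof that solutions of the compressible equations follow them.

The rigorous theory of the low Mach number limit goes back to \cite{KM}. Data carrying acoustic waves were treated in \cite{Uk,Sch,LM}. With no-slip walls, Desjardins, Grenier, Lions and Masmoudi \cite{DGLM} constructed the oscillating wall layer and showed that it damps free acoustic waves; see also \cite{JM}. Uniform estimates for strong solutions in domains with boundary were obtained in \cite{MRS} for Navier slip, and in \cite{MSWZ} for no-slip walls with vanishing vertical viscosity. Recent work treats large temperature variations \cite{GJJO} and stratification \cite{OW}. In this theory the velocity is bounded uniformly in $\eps$. Rayleigh's slip is then of size $O(\eps)$ and disappears in the limit. To retain it one must sustain a velocity of size $\eps^{-1/2}$, whose gradient is of size $\eps^{-1}$ at the wall, for about $\eps^{-1}$ periods.

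\smallskip

Our strategy has a parallel in the work of Lin and Liu \cite{LL} on the hydrostatic-incompressible limit. They separate the slow wave from the acoustic waves and track two energies. The first is the basic energy, weighted by an integrating factor that removes a linear term created by the background state. The second comes from the damped acoustic wave equation. It supplies what the first one misses, namely dissipation for the density gradient and a bound on $\eps\partial_t$ of the density fluctuation.

Here the background state is the intense sound wave, and the linear term it creates has size $\eps^{-1/2}$. This term cannot be averaged out, because it couples acoustic modes with $\omega_i-\omega_j\approx\omega$, and \eqref{NR} gives no lower bound on these differences. Such interactions change the energy. However, they preserve the wave action, that is, energy divided by frequency \cite{BG,AM}. We therefore take as integrating factor a Fourier multiplier in time, essentially the inverse of the frequency. It commutes with the viscous operator and with the no-slip condition. It cancels the singular term up to errors that involve one derivative of the density and two of the velocity, and the acoustic wave estimate controls exactly these errors.

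Precise statements are given in Section \ref{sec:main}. Informally, the results are as follows.

\begin{theorem}[Uniform stability]
If $\sup|a|$ is below a threshold independent of $\eps$, $G$ and the time interval, then for small $\eps$ system \eqref{CNS} has a unique smooth solution on any compact time interval on which \eqref{limit} has one.
\end{theorem}

\begin{theorem}[Asymptotic limit]
On such an interval, the average of $u$ over one acoustic period converges to $\su$, at the rate $\eps^{1/2}$ away from the wall. In particular, solutions that satisfy the no-slip condition converge to a flow that slips with velocity $u_R$.
\end{theorem}

In Section \ref{sec:formal} we derive \eqref{limit} and construct approximate solutions of any order. Section \ref{sec:linear} contains the linear analysis. The two theorems are proved in Sections \ref{sec:uniform} and \ref{sec:limit}. Section \ref{sec:remarks} discusses the slip and the hypotheses.

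\section{Formal asymptotic limit}\label{sec:formal}

\subsection{Scaling and typical values}

Let $L$ be the size of the container, $\nu_0$ the kinematic viscosity and $c_s$ the speed of sound. We measure velocities in units of $\nu_0/L$, so that $\eps=\nu_0/(c_sL)$. A wave of length $L$ has period $O(\eps)$ and a wall layer of thickness
\[
\delta:=\sqrt\eps .
\]
If its velocity is $A$, it drives a slip of size $\eps A^2$. Thus $A\simeq\delta^{-1}$ is the intensity at which streaming becomes nonlinear. For air and $L=0.1$\,m one has $\eps\approx4\cdot10^{-7}$, and this intensity corresponds to an acoustic velocity of about $0.2$\,m/s.

Put $\tau=t/\eps$, $\rho=1+\delta r$ and $u=\delta^{-1}v$. Let $h$ be the enthalpy, given by $h'(\rho)=p'(\rho)/\rho$ and $h(1)=0$. If $t$ and $\tau$ are treated as independent, \eqref{CNS} becomes
\begin{subequations}\label{scaled}
\begin{gather}
\partial_\tau r+\dv v+\delta\dv(rv)+\delta^2\partial_tr=0,\label{scaled1}\\
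\partial_\tau v+\frac1\delta\nabla h(1+\delta r)+\delta\,v\cdot\nabla v+\delta^2\partial_tv-\frac{\delta^2\cL v}{1+\delta r}=a\Re(e^{i\omega\tau}\nabla\varphi)+\delta^3G.\label{scaled2}
\end{gather}
\end{subequations}

\subsection{Interior and layer equations}

Near $\Gamma$ write $x=y+d\,n(y)$, with $y\in\Gamma$ and $d=\dist(x,\Gamma)$, and let $z=d/\delta$. Fix a cutoff $\vartheta(d)$ supported in this collar and equal to $1$ near $d=0$. We look for
\begin{equation}\label{ansatz}
r=\sum_{j\ge0}\delta^j(r_j+\vartheta\Theta_j),\qquad v=\sum_{j\ge0}\delta^j\big(v_j+\vartheta(V_j+W_jn)\big).
\end{equation}
The \emph{interior profiles} $r_j,v_j$ depend on $(t,\tau,x)$. The \emph{layer profiles} $\Theta_j,V_j,W_j$ depend on $(t,\tau,y,z)$ and decay exponentially in $z$ with all their derivatives, and $V_j$ is tangent to $\Gamma$. All profiles are smooth, vanish for $t\le0$, and are trigonometric polynomials in $\omega\tau$. We write $\overline f$ for the mean in $\tau$, $\widetilde f=f-\overline f$, and $\partial_\tau^{-1}$ for the primitive with mean zero. The no-slip condition reads
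\begin{equation}\label{bc}
v_j|_\Gamma+(V_j+W_jn)|_{z=0}=0 .
\end{equation}

In the interior, \eqref{scaled} gives
\begin{equation}\label{interior}
\partial_\tau r_j+\dv v_j=A_j,\qquad\partial_\tau v_j+\nabla r_j=B_j,
\end{equation}
where $A_j$ and $B_j$ involve only profiles of index less than $j$. Let $\zeta_j=\curl v_j$, let $[\cdot]_j$ be the coefficient of $\delta^j$, and let $\equiv$ denote equality modulo a gradient. For $j\ge1$,
\begin{equation}\label{Bj}
B_j\equiv-\sum_{i+l=j-1}\zeta_i\times v_l-\partial_tv_{j-2}+\Big[\frac{\cL v}{1+\delta r}\Big]_{j-2}+\mathbf 1_{j=3}\,G .
\end{equation}
Each nonzero harmonic of \eqref{interior} reduces to a Neumann problem for $\Delta+k^2\omega^2$. By \eqref{NR}, $(\widetilde r_j,\widetilde v_j)$ is therefore uniquely determined by $\widetilde A_j$, $\widetilde B_j$ and $\widetilde v_j\cdot n|_\Gamma$.

In the layer we subtract the interior equations, and expand the interior profiles and the geometric coefficients in powers of $d=\delta z$. On layer profiles,
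\[
\nabla=\delta^{-1}n\,\partial_z+\nabla_\Gamma+O(\delta),\qquad\delta^2\cL=(\mu+\mu'n\otimes n)\partial_z^2+O(\delta).
\]
Take the coefficient of $\delta^{j-1}$ in \eqref{scaled1} and in the normal part of \eqref{scaled2}, and the coefficient of $\delta^j$ in the tangential part. For $j=0$ the first two give $W_0=\Theta_0=0$. Using this and \eqref{bc}, we obtain
\begin{subequations}\label{layer}
\begin{gather}
\partial_zW_j=(\cdots),\qquad\partial_z\Theta_j=(\cdots),\label{layer1}\\
(\partial_\tau-\mu\partial_z^2)V_j+\nabla_\Gamma\Theta_j+(W_j-W_j|_{z=0})\,\partial_zV_0=(\cdots).\label{layer2}
\end{gather}
\end{subequations}
Here $(\cdots)$ stands for layer profiles built from profiles of index less than $j$, and is zero for $j=0$. Equations \eqref{layer1} and the mean of \eqref{layer2} are solved by integration from $z=\infty$. The oscillating part of \eqref{layer2} has a unique decaying solution with any prescribed value at $z=0$.

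\subsection{The streaming approximation}\label{sec:stream}

\noindent\textbf{The sound wave.} Let $s=z\sqrt{\omega/2\mu}$ and $\varkappa=1+i$. At order zero we take
\begin{equation}\label{order0}
v_0=a\Re(Ue^{i\omega\tau}),\qquad r_0=a\Re\Big(\frac i\omega\dv U\,e^{i\omega\tau}\Big),\qquad V_0=-a\Re\big(U(y)e^{i\omega\tau-\varkappa s}\big).
\end{equation}
For $j=1$, \eqref{layer1} reads
\begin{equation}\label{order1}
\partial_zW_1+\dv_\Gamma V_0=0,\qquad\Theta_1=0 .
\end{equation}
In particular $\overline W_1=0$.

\smallskip\noindent\textbf{The slip.} In \eqref{layer2} with $j=1$, the terms linear in $V_0$ have mean zero. The mean of the equation is therefore
\begin{multline*}
\mu\partial_z^2\overline V_1=\overline{\big((v_0+V_0)\cdot\nabla_\Gamma(v_0+V_0)-v_0\cdot\nabla_\Gamma v_0\big)_{\rm tan}}\\
+\overline{\Big(z\,n\cdot\partial_nv_0-\int_0^z\dv_\Gamma V_0\Big)\partial_zV_0}+\overline{r_0\,\mu\partial_z^2V_0},
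\end{multline*}
with $v_0$ and $r_0$ evaluated on $\Gamma$. The last term equals $\overline{r_0\partial_\tau V_0}=\overline{V_0\dv v_0}$. Since $U$ is a gradient, $\Re(U^*\cdot\nabla U)=\frac12\nabla|U|^2$. Inserting \eqref{order0} gives
\begin{multline*}
\frac{\omega}{a^2}\partial_s^2\overline V_1=\frac12\nabla_\Gamma|U|^2\big(e^{-2s}-2\Re e^{-\varkappa s}\big)\\
+\Re\Big[U\Big(\partial_nU_n^*\,\varkappa se^{-\varkappa s}+i\dv_\Gamma U^*\,(e^{-\varkappa s}-e^{-2s})-\dv U^*\,e^{-\varkappa s}\Big)\Big].
\end{multline*}
Now $\overline V_1|_{z=0}=\int_0^\infty s\,\partial_s^2\overline V_1\,ds$, and
\[
\int_0^\infty se^{-2s}ds=\frac14,\qquad\int_0^\infty se^{-\varkappa s}ds=-\frac i2,\qquad\int_0^\infty\varkappa s^2e^{-\varkappa s}ds=-i .
\]
Since $\dv U=\dv_\Gamma U+\partial_nU_n$ on $\Gamma$, we find $\overline V_1|_{z=0}=-u_R$. Thus \eqref{bc} gives $\overline v_1|_\Gamma=u_R$.

\smallskip\noindent\textbf{The mean equations.} Let $\xi=\partial_\tau^{-1}v_0$, so that $r_0=-\dv\xi$. Then
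\[
u_S=\overline{\xi\cdot\nabla v_0}=\tfrac12\overline{\xi\cdot\nabla v_0-v_0\cdot\nabla\xi},\qquad\dv u_S=\overline{v_0\cdot\nabla r_0}=\dv\overline{r_0v_0}.
\]
Being a Lie bracket of tangent fields, $u_S$ is tangent to $\Gamma$. The mean of the first equation in \eqref{interior} gives $\dv(\overline v_1+u_S)=0$.

For a divergence-free field $\zeta$ and any fields $A,B$, one has
\[
\curl(\zeta\times B)\times A-\curl(\zeta\times A)\times B=\zeta\times(A\cdot\nabla B-B\cdot\nabla A)-\nabla\big((\zeta\times B)\cdot A\big).
\]
Take $A=\xi$, $B=v_0$ and $\zeta$ independent of $\tau$. Averaging and integrating by parts in $\tau$, we get
\begin{equation}\label{vortex}
-\overline{\curl(\zeta\times\xi)\times v_0}\equiv\zeta\times u_S .
\end{equation}

The mean of the second equation in \eqref{interior} requires $\overline B_j\equiv0$. Since $\zeta_0=0$, we have $B_1\equiv0$ and hence $\widetilde\zeta_1=0$. As $\overline v_0=0$, this gives $\overline B_2\equiv0$. Next, $\widetilde\zeta_2=\partial_\tau^{-1}\curl\widetilde B_2=-\curl(\overline\zeta_1\times\xi)$. By \eqref{Bj} and \eqref{vortex},
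\[
\overline B_3\equiv-\partial_t\overline v_1-\overline\zeta_1\times(\overline v_1+u_S)+\mu\Delta\overline v_1-\overline{r_0\cL v_0}+G .
\]
Finally $-\overline{r_0\cL v_0}=\nu\,\overline{r_0\nabla\partial_\tau r_0}=F_E$. Thus $\overline v_1=\su$ solves \eqref{limit}.

\subsection{Approximate solutions of any order}

After a smooth lifting of its divergence and boundary data, \eqref{limit} is an incompressible Navier--Stokes system with lower-order terms. All compatibility conditions hold because the data vanish for $t\le0$. By the classical theory \cite{Tem}, it has a unique maximal smooth solution on $(-\infty,T_*)\times\overline\Omega$, with $0<T_*\le\infty$. Its linearization has a smooth solution on the same interval for any smooth force, divergence and boundary data that vanish for $t\le0$ and satisfy the flux condition.

\begin{proposition}\label{prop:wkb}
There are profiles, defined for $t<T_*$, that satisfy \eqref{bc}, \eqref{interior} and \eqref{layer} for all $j$, as well as \eqref{order0}, \eqref{order1} and $\overline v_1=\su$. Truncate \eqref{ansatz} after $j=N$, set $\tau=t/\eps$, and let $(\rho^N,u^N)=(1+\delta r,\delta^{-1}v)$. Then $u^N|_\Gamma=0$. The pair solves the continuity equation up to an error $\eps E_1$, and the momentum equation divided by $\rho$ up to an error $E_2$. For every $T<T_*$, $E=(E_1,E_2)$ satisfies
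\begin{equation}\label{residual}
|(\eps\partial_t)^i(\eps\nabla)^\alpha E|\le C_{i,\alpha,N,T}\,\delta^{N-3}\qquad\text{for }t\le T .
\end{equation}
\end{proposition}

\begin{proof}
We first add an unknown $\sum_j\delta^j\kappa_j(t)$ to the right side of \eqref{scaled1}, and show at the end that it vanishes. Let $j\ge1$. Suppose that the profiles of index less than $j$ are known, that $\overline B_j\equiv0$, and that $\overline B_{j+1}\equiv0$ whenever $\partial_\tau\zeta_j=\curl\widetilde B_j$. By Section \ref{sec:stream}, this holds for $j=1$.

Solve \eqref{layer1} for $W_j$ and $\Theta_j$. Solve the oscillating part of \eqref{interior} with $\widetilde v_j\cdot n=-\widetilde W_j|_{z=0}$. Solve $\nabla\overline r_j=\overline B_j$, and fix the free function of $t$ so that the coefficient of $\delta^j$ in the expansion of $\int_\Omega\overline r\,dx$ vanishes. Solve \eqref{layer2} for $\overline V_j$, and for $\widetilde V_j$ with the boundary value given by \eqref{bc}.

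It remains to choose $\overline v_j$. For $j=1$ we take $\su$ and $\kappa_1=0$. Let $j\ge2$. Modulo gradients, profiles of index $j+1$ enter $\overline B_{j+2}$ only through $-\overline{\widetilde\zeta_{j+1}\times v_0}$. Substitute $\widetilde\zeta_{j+1}=\partial_\tau^{-1}\curl\widetilde B_{j+1}$. The part of this field that depends on $\overline v_j$ is $-\curl(\overline\zeta_j\times\xi)$. By \eqref{vortex}, the condition $\overline B_{j+2}\equiv0$ becomes
\[
\partial_t\overline v_j+\curl\overline v_j\times(\su+u_S)+\curl\su\times\overline v_j-\mu\Delta\overline v_j+\nabla\pi_j=\text{known terms}.
\]
We solve this with $\dv\overline v_j=\overline A_j+\kappa_j$ and the boundary value given by \eqref{bc}, choosing $\kappa_j(t)$ to meet the flux condition. This closes the induction.

By Taylor's formula and the decay of the layer profiles, the truncated sums solve the modified system \eqref{scaled} up to $O(\delta^N)$. The same bound holds after applying $\partial_t$, $\partial_\tau$ and $\delta\nabla$. Integrate the modified continuity equation over $\Omega$ and average in $\tau$. Since $v|_\Gamma=0$,
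\[
|\Omega|\sum_{j\le N}\delta^j\kappa_j=\delta^2\partial_t\int_\Omega\overline r\,dx+O(\delta^N)=O(\delta^N).
\]
As $N$ is arbitrary, every $\kappa_j$ vanishes. Undoing the scaling gives \eqref{residual}.
\end{proof}

\section{Reformulation, wave analysis, and energy structure}\label{sec:linear}

\subsection{Main theorems and reformulation}\label{sec:main}

\begin{theorem}[Uniform stability]\label{thm:uniform}
Assume \eqref{NR}. There is $a_0>0$, depending only on $\Omega,p,\mu,\mu',\varphi,\omega$, with the following property. Let $\sup|a|\le a_0$, let $G$ be arbitrary, and let $0<T<T_*$ and $N\ge1$. Then there are $\eps_0,C>0$ such that, for $0<\eps<\eps_0$, system \eqref{CNS} has a unique smooth solution on $(-\infty,T]\times\overline\Omega$, and
\begin{equation}\label{main-est}
\eps^{-1}|\rho-\rho^N|+|u-u^N|\le C\eps^{N/2}\qquad\text{on }[0,T]\times\Omega .
\end{equation}
\end{theorem}

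Denote the average over one acoustic period by
\[
\langle u\rangle(t,x)=\frac{\omega}{2\pi\eps}\int_{t-2\pi\eps/\omega}^tu(t',x)\,dt' .
\]

\begin{theorem}[Asymptotic limit]\label{thm:limit}
Under the same assumptions there are $C,c>0$ such that, for small $\eps$,
\begin{equation}\label{main-lim}
|\rho-1|\le C\sqrt\eps,\qquad|\langle u\rangle-\su|\le C\big(\sqrt\eps+e^{-c\,\dist(x,\Gamma)/\sqrt\eps}\big)\qquad\text{on }[0,T]\times\Omega .
\end{equation}
In particular $\|\langle u\rangle-\su\|_{L^\infty(0,T;L^2)}\le C\eps^{1/4}$, and $u\to\su$ in the sense of distributions.
\end{theorem}

\begin{remark}[Size of the flow]
The threshold $a_0$ does not depend on $\eps$. The sound therefore has velocity of order $\eps^{-1/2}$, and the slip is of order one. There is no restriction on the size of $G$, of $\su$, or of the derivatives of $a$.
\end{remark}

We use the following classical facts for fixed $\eps$ \cite{MN,Val}. System \eqref{CNS} has a unique maximal solution. It is smooth, since the force vanishes for $t\le0$. It can be continued as long as $\rho$ stays away from zero and $(\rho,u)$ stays bounded in $H^3(\Omega)$. The system linearized at a smooth state with positive density, whose velocity vanishes on $\Gamma$, has a unique smooth solution for any smooth source that vanishes for $t\le0$.

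\smallskip

Fix $N\ge2$, write $(\rho^{\rm a},u^{\rm a})=(\rho^N,u^N)$, and put
\[
\rho=\rho^{\rm a}+\eps q,\qquad u=u^{\rm a}+w,\qquad X=(q,w).
\]
Define the acoustic operator $\cA X=(\dv w,\nabla q)$ and
\[
\cM X=\partial_tX+\eps^{-1}\cA X-(0,\cL w).
\]
Then \eqref{CNS} is equivalent to
\begin{equation}\label{pert}
(\cM+\cP)X=Q-E,\qquad w|_\Gamma=0,\qquad X=0\ \text{ for }t\le0,
\end{equation}
where
\begin{align*}
\cP_1X&=\dv(qu^{\rm a})+\eps^{-1}\dv\big((\rho^{\rm a}-1)w\big),\\
\cP_2X&=u^{\rm a}\cdot\nabla w+w\cdot\nabla u^{\rm a}+\eps^{-1}\nabla\big((h'(\rho^{\rm a})-1)q\big)+\frac{\rho^{\rm a}-1}{\rho^{\rm a}}\cL w+\frac{\eps q}{(\rho^{\rm a})^2}\cL u^{\rm a},\\
Q_1&=-w\cdot\nabla q-q\dv w,\\
Q_2&=-w\cdot\nabla w-\eps^{-2}\nabla\big(h(\rho)-h(\rho^{\rm a})-\eps h'(\rho^{\rm a})q\big)-\frac{\eps q}{\rho\rho^{\rm a}}\cL w+\frac{\eps^2q^2}{\rho(\rho^{\rm a})^2}\cL u^{\rm a}.
\end{align*}

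Below, $C_0$ and the constants implied by $\lesssim$ depend only on $\Omega,p,\mu,\mu',\varphi,\omega$. Constants $C$ may also depend on $a,G,T,N$, but never on $\eps$. We take $a_0\le1$, and $\eps$ so small that $C\delta^{1/2}\le a_0$ for each of the finitely many $C$ that occur.

Let $V=\vartheta V_0$, and write $u^{\rm a}=\delta^{-1}(v_0+V)+u'$ and $\rho^{\rm a}=1+\delta r_0+\eps\rho'$. Introduce the symmetric operator
\[
HX=\big(h''(1)r_0q+v_0\cdot w,\ qv_0+r_0w\big).
\]
Since $\curl v_0=0$, we have $v_0\cdot\nabla w+w\cdot\nabla v_0=\nabla(v_0\cdot w)+\curl w\times v_0$. Therefore
\begin{equation}\label{split}
\cP X=\frac1\delta\cA(HX)+\frac1\delta(0,\curl w\times v_0)+\frac1\delta\big(V\cdot\nabla q,\ V\cdot\nabla w+w\cdot\nabla V\big)+\cP'X,
\end{equation}
with
\begin{align*}
\cP_1'X&=u'\cdot\nabla q+q\dv(\delta^{-1}V+u')+\dv(\rho'w),\\
\cP_2'X&=u'\cdot\nabla w+w\cdot\nabla u'+\nabla(c_1q)+\delta c_2\cL w+c_3q,\\
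c_1&=\frac{h'(\rho^{\rm a})-1-\delta h''(1)r_0}{\eps},\qquad c_2=\frac{\rho^{\rm a}-1}{\delta\rho^{\rm a}},\qquad c_3=\frac{\eps\cL u^{\rm a}}{(\rho^{\rm a})^2}.
\end{align*}
By $W_0=\Theta_0=0$, \eqref{order1} and the decay of the layer profiles,
\begin{equation}\label{coeff}
\begin{gathered}
(1+d/\delta)\big(|V|+d|\nabla V|\big)+|c_2|+\delta|c_3|\lesssim a_0,\\
|u'|+d|\nabla u'|+|\dv(\delta^{-1}V+u')|+|(\rho',c_1)|+|\nabla(\rho',c_1,c_2)|+d|c_3|\le C .
\end{gathered}
\end{equation}
The same bounds hold after applying $\eps\partial_t$ to each coefficient. We use them together with Hardy's inequality $\|w/d\|_{L^2}\lesssim\|\nabla w\|_{L^2}$.

\subsection{Linear wave analysis}

The spectrum of the inviscid acoustic operator is $i\Sigma$, where $\Sigma=\{\pm\omega_j:j\ge0\}$. The slow wave is the part $\mathbb Pw$ given by the Leray projection, and it has frequency zero. The next lemma says that, in spite of the wall layer, each wave stays within $O(\delta)$ of its own frequencies. In this subsection, functions depend only on $x$ and are complex valued, and $\|\cdot\|$ is the norm of $L^2(\Omega)$.

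\begin{lemma}\label{lem:waves}
Let $\sigma\in\R$ and $X=(q,w)\in H^1\times(H^2\cap H_0^1)$. Define $g$, $f$ and $D$ by
\[
(i\sigma+\cA)X=\eps(g,f+\cL w),\qquad D=\|X\|_{H^1}+\eps\|\nabla^2w\|+\delta\|(g,f)\| .
\]
Fix $c_*\in(0,1)$. With constants that may also depend on $c_*$:
\begin{enumerate}
\item[(a)] $|\sigma|\,\|X\|\lesssim D$.
\item[(b)] $\big|\int_\Omega(i\sigma+\cA)X\cdot\Psi^*\big|\lesssim\delta D\|\Psi\|_{H^1}$ for all $\Psi\in H^1(\Omega)$.
\item[(c)] If $|\sigma|\ge c_*$, then $\|\mathbb Pw\|\lesssim\delta D$.
\item[(d)] If $|\sigma|\le1/c_*$ and $\dist(\sigma,\Sigma)\ge c_*$, then $\|X\|\lesssim\delta D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is read off from the equation. For (b), integrate the viscous term by parts. The boundary term is controlled by
\[
\eps\|\nabla w\|_{L^2(\Gamma)}\lesssim\eps\|w\|_{H^1}^{1/2}\|w\|_{H^2}^{1/2}\lesssim\delta D .
\]

For (c) we smooth $\mathbb Pw$ as in \cite{EG}. Extend $w$ and $\mathbb Pw$ by zero, so that $w\in H^1(\R^3)$ and $\dv\mathbb Pw=0$ in $\R^3$. Let $\Xi$ be the time-$\delta$ flow of a fixed field in $C_c^\infty(\R^3)$ that equals $n(y)$ near $\Gamma$. Push $\mathbb Pw$ forward by the Piola transform of $\Xi$, and mollify at scale $\delta/2$. This gives $\psi\in C_c^\infty(\Omega)$ with $\dv\psi=0$ and $\|\psi\|+\delta\|\nabla\psi\|\lesssim\|\mathbb Pw\|$. The adjoint operations are mollification and $w\mapsto(D\Xi)^{\top}w\circ\Xi$, and each changes $w$ by $O(\delta\|w\|_{H^1})$ in $L^2$. Hence
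\[
\Big|\int w\cdot(\mathbb Pw-\psi)^*\Big|\lesssim\delta D\|\mathbb Pw\| .
\]
Testing the second equation with $\psi$ eliminates $\nabla q$ and gives
\[
|\sigma|\Big|\int w\cdot\psi^*\Big|\le\eps\|f\|\|\psi\|+\eps\mu\|\nabla w\|\|\nabla\psi\|\lesssim\delta D\|\mathbb Pw\| .
\]
Together these give $\|\mathbb Pw\|^2\lesssim\delta D\|\mathbb Pw\|$.

For (d), solve $\Delta\phi+\sigma^2\phi=q$ with $\partial_n\phi|_\Gamma=0$, so that $\|\phi\|_{H^2}\lesssim\|q\|$. The field $\Psi=(i\sigma\phi,-\nabla\phi)$ satisfies $(i\sigma+\cA)\Psi=(-q,0)$. Integration by parts in (b) gives $\|q\|^2\lesssim\delta D\|q\|$. The first equation then yields $\|w-\mathbb Pw\|\lesssim\|\dv w\|\lesssim\delta D$, and (c) completes the proof.
\end{proof}

\subsection{Acoustic wave structure}

The basic energy dissipates only $\nabla w$. We now show that this quantity controls $\nabla q$, $\eps\partial_tX$ and $\eps\nabla^2w$. This is the counterpart of the acoustic wave estimate of \cite{LL}. The wall is treated by the method of Matsumura and Nishida \cite{MN}.

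From now on, $I=(-\infty,T_1)$ with $T_1\le\infty$, and $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and inner product of $L^2(I\times\Omega)$. Let $\partial=(\eps^2\partial_t,\eps\nabla)$ and $\|\phi\|_k=\sum_{|\alpha|\le k}\|\partial^\alpha\phi\|$. For $X=(q,w)$ and $F=(g,f)$, put
\[
\cN_k(X)=\|X\|_k+\|\nabla X\|_k+\eps\|\partial_tX\|_k+\eps\|\nabla^2w\|_k,\qquad\cS_k(F)=\eps\|F\|_k+\eps^2\|\nabla g\|_k .
\]
For a vector field $b$, let $\theta_k(b)$ be the least constant such that
\[
\eps\|\partial^\beta b\,\partial^\alpha\phi\|\le\theta_k(b)\|\phi\|_k\qquad\text{for all }\phi,\ |\alpha|\le k,\ |\alpha|+|\beta|\le k+1 .
\]

\begin{proposition}[Acoustic wave estimate]\label{prop:acoustic}
Let $0\le k\le3$, and let $\eps+\theta_k(b)$ be smaller than a constant depending only on $\Omega,\mu,\mu'$. Suppose that
\[
\cM X+(b\cdot\nabla q,0)=F,\qquad w|_\Gamma=b|_\Gamma=0 .
\]
If $T_1<\infty$, and $X,b$ are smooth up to $t=T_1$ with $X=0$ for $t\le0$, then
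\begin{equation}\label{acoustic}
\cN_k(X)\lesssim\|q\|+\|\nabla w\|+\|q(T_1)\|_{L^2(\Omega)}+\cS_k(F).
\end{equation}
If $T_1=\infty$, $b=0$ and $\cN_{k+1}(X)<\infty$, the same holds without the term at $T_1$.
\end{proposition}

\begin{proof}
Use the variables $(t/\eps^2,x/\eps)$, and replace $b$ and $F$ by $\eps b$ and $\eps^2F$. In $\Omega/\eps$ the system is
\[
\partial_tq+b\cdot\nabla q+\dv w=g,\qquad\partial_tw+\nabla q-\cL w=f,
\]
and $\|\cdot\|_k$ is the usual Sobolev norm in space and time. In the new variables, set
\begin{gather*}
\Lambda=\|\nabla X\|_k+\|\partial_tX\|_k+\|\nabla^2w\|_k,\qquad S=\|F\|_k+\|\nabla g\|_k,\qquad\theta=\eps+\theta_k(b),\\
\cR^2=\|\nabla w\|^2+\|q(T_1)\|_{L^2}^2+S^2+S\Lambda+\theta\Lambda^2 .
\end{gather*}
It suffices to prove $\Lambda\lesssim\cR$. Indeed, $S\Lambda+\theta\Lambda^2$ can then be absorbed, and the remaining term $\|X\|_k$ of $\cN_k$ is controlled by $\|q\|$, Poincar\'e's inequality and the other terms of $\cN_k$.

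Extend $n$ smoothly to the domain, and put $\partial_n=n\cdot\nabla$ and $Z=\nabla-n\partial_n$. The three components of $Z$ are tangent to the boundary, and all derivatives of their coefficients are $O(\eps)$. Let $Y$ denote a product of $|Y|$ factors taken from $\partial_t,Z_1,Z_2,Z_3$. Then $Yw=0$ on the boundary. Every commutator below has $L^2$ norm $O(\theta\Lambda+\eps S)$.

\emph{Step 1: tangential derivatives.} Let $1\le|Y|\le k$, or let $Y=Z_iY'$ with $|Y'|\le k$. Apply $Y$ to the system and test with $YX$. Since $\|YX\|\lesssim\Lambda$,
\[
\tfrac12\|YX(T_1)\|_{L^2}^2+\mu\|\nabla Yw\|^2\le|(Yg,Yq)|+|(Yf,Yw)|+C_0\theta\Lambda^2 .
\]
Both products are $O(S\Lambda)$; if $Y=Z_iY'$, we integrate $Z_i$ by parts in the second one. Hence
\begin{equation}\label{tang}
\|Yq(T_1)\|_{L^2}+\|\nabla Yw\|\lesssim\cR .
\end{equation}
This also holds for $|Y|=0$, by the definition of $\cR$.

\emph{Step 2: one more time derivative.} Let $|Y|\le k$. The first equation and \eqref{tang} give $\|\partial_tYq\|\lesssim\cR$. Apply $Y$ to the second equation and test with $\partial_tYw$. In the pressure term, integrate by parts in space and then in time. We get
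\[
\|\partial_tYw\|^2+\frac\mu2\|\nabla Yw(T_1)\|_{L^2}^2\le-(\partial_tYq,\dv Yw)+\int Yq\dv Yw\,dx\Big|_{t=T_1}+C_0\cR\|\partial_tYw\| .
\]
Thus $\|\partial_tYw\|\lesssim\cR$.

\emph{Step 3: normal derivatives.} We prove by induction on $l\ge0$ that
\begin{equation}\label{induct}
\|\nabla^{l+2}Yw\|+\|\nabla^{l+1}Yq\|\lesssim\cR\qquad\text{whenever }l+|Y|\le k .
\end{equation}
For such $l$ and $Y$ we already know that
\begin{equation}\label{known}
\|\nabla^l\partial_tYw\|+\|\nabla^{l+1}ZYw\|\lesssim\cR .
\end{equation}
For $l=0$ this is Steps 1 and 2. For $l\ge1$ the second term is covered by the case $l-1$ of \eqref{induct}. The first term is covered by \eqref{tang} if $l=1$, and by the case $l-2$ if $l\ge2$.

Since $\cL=\nu\nabla\dv-\mu\curl\curl$ and $n\times\nabla=n\times Z$, the normal part of the second equation is
\begin{equation}\label{normal}
\partial_nq-\nu\partial_n\dv w=n\cdot(f-\partial_tw)-\mu(n\times Z)\cdot\curl w .
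\end{equation}
Substitute $\dv w=g-\partial_tq-b\cdot\nabla q$ and apply $\partial_n^lY$. By \eqref{known}, the function $\phi=\partial_n^lY\partial_nq$ satisfies
\[
\|\nu(\partial_t+b\cdot\nabla)\phi+\phi\|\lesssim\cR .
\]
Testing with $\phi$ gives $\|\phi\|\lesssim\cR$. Going back to \eqref{normal}, we obtain $\|\partial_n^{l+1}Y\dv w\|\lesssim\cR$. Together with \eqref{known} and $\nabla=Z+n\partial_n$, this yields $\|\nabla^{l+1}\dv Yw\|\lesssim\cR$.

Finally we use the regularity of the Stokes problem in $\Omega$ \cite[Chapter IV]{Gal}: if $w|_\Gamma=0$, then
\[
\|w\|_{H^{l+2}}+\|\nabla q\|_{H^l}\lesssim\|-\mu\Delta w+\nabla q\|_{H^l}+\|\dv w\|_{H^{l+1}} .
\]
After dilation, the lower-order terms on the right carry a factor $\eps$. Apply this to $(Yq,Yw)$. Up to commutators, $-\mu\Delta Yw+\nabla Yq=Yf-\partial_tYw+\mu'\nabla\dv Yw$, and \eqref{induct} follows.

Taking $Y=\partial_t^j$ in \eqref{tang} and \eqref{induct} bounds $\|\nabla X\|_k+\|\nabla^2w\|_k$. The equations then bound $\|\partial_tX\|_k$. Thus $\Lambda\lesssim\cR$.
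\end{proof}

The operator $\cP$ is a small perturbation for this estimate. Indeed, for every $\alpha$,
\[
|\partial^\alpha(u^{\rm a},\dv u^{\rm a})|\le\frac C\delta,\qquad|\partial^\alpha(\rho^{\rm a}-1,\nabla\rho^{\rm a})|\le C\delta,\qquad|\partial^\alpha\cL u^{\rm a}|\le\frac C{\delta^3},
\]
and $|\partial^\alpha\nabla u^{\rm a}|\le C(\delta^{-1}+\delta^{-2}e^{-cz})$. In the term $w\cdot\nabla u^{\rm a}$ we use Hardy's inequality when no derivative falls on $w$, and $\|\partial^\alpha w\|\le\eps\cN_k(X)$ when $1\le|\alpha|\le k$. This gives, for $k\le3$,
\begin{equation}\label{small}
\theta_k(u^{\rm a})\le C\delta,\qquad\cS_k\big(\cP X-(u^{\rm a}\cdot\nabla q,0)\big)\le C\delta\,\cN_k(X),\qquad\cS_0(\cP X)\le C\delta\,\cN_1(X).
\end{equation}

\subsection{Linear energy structure}

Testing \eqref{pert} with $X$ only bounds the growth rate by $C/\delta$. The next estimate replaces the resulting factor $e^{CT/\delta}$ by a power of $\eps$.

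\begin{proposition}[Weighted energy estimate]\label{prop:linear}
There is $a_0>0$, depending only on $\Omega,p,\mu,\mu',\varphi,\omega$, such that the following holds if $\sup|a|\le a_0$ and $\eps$ is small. Let $T_1\le T$, and let $X$ be smooth up to $t=T_1$, with $X=0$ for $t\le0$ and $w|_\Gamma=0$. Then
\begin{equation}\label{linear}
\|X\|+\|\nabla w\|\le C\eps^{-2}\cS_1\big((\cM+\cP)X\big),
\end{equation}
with $C$ independent of $\eps$ and $T_1$.
\end{proposition}

\begin{proof}
\emph{Step 1: extension to all times.} Multiply all profiles by a smooth function of $t$ with values in $[0,1]$, equal to $1$ for $t\le T$ and to $0$ for $t\ge T'$, where $T<T'<T_*$. Then $a\in C_c^\infty(\R)$, and \eqref{coeff} and \eqref{small} hold on $\R$. Extend $F=(\cM+\cP)X$ smoothly past $T_1$ by Seeley's extension \cite{See} on the time scale $\eps^2$. The extension has compact support, and $\cS_1(F)$ grows at most by a fixed factor. Solving the linear system with this source extends $X$. For large $t$ we have $\cM X=0$, so the energy is nonincreasing and $\nabla w$ is square integrable.

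Let $\gamma\ge1$ be a constant to be chosen. Replace $X$ and $F$ by $e^{-\gamma t}X$ and $e^{-\gamma t}F$, so that
\begin{equation}\label{conj}
(\gamma+\cM+\cP)X=F\qquad\text{on }\R\times\Omega .
\end{equation}
Apply \eqref{acoustic} with $k=1$ and $b=u^{\rm a}$ on $(-\infty,T_2)$. Absorb the terms $\gamma X$ and $\cP X-(u^{\rm a}\cdot\nabla q,0)$ by \eqref{small}, and let $T_2\to\infty$. With all norms now taken over $I=\R$,
\begin{equation}\label{N1}
\cN_1(X)\lesssim\|q\|+\|\nabla w\|+\cS_1(F).
\end{equation}

\emph{Step 2: the integrating factor.} Let $\widehat\phi(\lambda)$ be the unitary Fourier transform in $t$, and let $\sigma=\eps\lambda$. Put $\sigma_0=\omega_1/2$, $K=\delta^{-1/2}$ and
\[
\m(\sigma)=\begin{cases}1/\sigma_0,&|\sigma|\le\sigma_0,\\1/|\sigma|,&\sigma_0\le|\sigma|\le K,\\1/K,&|\sigma|\ge K,\end{cases}
\qquad\|\phi\|_\m^2=\int_\R\m(\eps\lambda)\|\widehat\phi(\lambda)\|_{L^2(\Omega)}^2\,d\lambda .
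\]
We also write $\m$ for the corresponding Fourier multiplier. It is real and symmetric, and it commutes with $\cM$. Clearly
\begin{equation}\label{compare}
\delta^{1/4}\|\phi\|\le\|\phi\|_\m\lesssim\|\phi\|,\qquad\m(\sigma\pm\omega)\lesssim\m(\sigma).
\end{equation}
Since $\m\simeq(1+|\sigma|)^{-1}+\delta^{1/2}$, the norm $\|\cdot\|_\m$ is equivalent to the sum of the $H^{-1/2}$ norm in $\tau$ and $\delta^{1/4}$ times the $L^2$ norm. A bounded function that is Lipschitz in $\tau$ is a multiplier of $L^2$ and of $H^1$. By interpolation and duality, it is also a multiplier of $H^{-1/2}$. Thus
\begin{equation}\label{mult}
\|c\,\phi\|_\m\lesssim\sup\big(|c|+|\eps\partial_tc|\big)\,\|\phi\|_\m .
\end{equation}
Hardy's inequality holds at each frequency, and hence also in $\|\cdot\|_\m$.

Let $D_X(\lambda)$ be the quantity $D$ of Lemma \ref{lem:waves} for $\widehat X(\lambda)$, and let $\cD(X)^2=\int\m D_X^2\,d\lambda$. Then
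\[
\cD:=\cD(X)\simeq\|X\|_\m+\|\nabla X\|_\m+\eps\|\nabla^2w\|_\m+\delta\|\cM X\|_\m .
\]
By \eqref{mult} and $\cM(aX)=a\cM X+a'X$,
\begin{equation}\label{aX}
\cD(aX)\lesssim a_0\cD .
\end{equation}
We claim that
\begin{equation}\label{Dbound}
\cD\lesssim\|X\|_\m+\|\nabla w\|_\m+\eps^{-1}\cS_1(F).
\end{equation}
Apply Proposition \ref{prop:acoustic} with $k=0$ and $b=0$ to $\m^{1/2}X$. By \eqref{conj}, \eqref{small}, \eqref{N1} and \eqref{compare}, its source satisfies
\[
\cS_0(\m^{1/2}\cM X)\lesssim\cS_1(F)+C\gamma\delta\,\cN_1(X)\lesssim\cS_1(F)+C\gamma\delta^{3/4}\big(\|q\|_\m+\|\nabla w\|_\m\big).
\]
For small $\eps$ this bounds the first three terms of $\cD$. By \eqref{split}, \eqref{coeff} and \eqref{mult}, $\delta\|\cP X\|_\m$ is bounded by $C_0$ times these three terms. So \eqref{conj} bounds the fourth term, and \eqref{Dbound} follows.

Now test \eqref{conj} with $\m X$. The operators $\partial_t$ and $\cA$ are skew-symmetric, so
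\begin{equation}\label{energy}
\gamma\|X\|_\m^2+\mu\|\nabla w\|_\m^2\le\|F\|_\m\|X\|_\m+|(\cP X,\m X)| .
\end{equation}
We estimate the terms of \eqref{split} from right to left. The constants $C$ in Steps 3--5 do not depend on $\gamma$.

\emph{Step 3: regular terms and the wall layer.} Use \eqref{coeff}, \eqref{mult} and Hardy's inequality, and integrate by parts once in the term $\delta c_2\cL w$. This gives
\[
|(\cP'X,\m X)|\le C\|X\|_\m\cD+C\delta\cD^2 .
\]
In the same way,
\[
\frac1\delta|(V\cdot\nabla w+w\cdot\nabla V,\m w)|\le\Big\|\frac d\delta(V\cdot\nabla w+w\cdot\nabla V)\Big\|_\m\Big\|\frac wd\Big\|_\m\lesssim a_0\cD^2 .
\]
The density does not vanish on $\Gamma$, so its term needs another argument. The field $U(y)$ is tangent to the level surfaces $\Gamma_d$ of $d$. Hence $U(y)\cdot\nabla$ maps $H^{1/2}(\Gamma_d)$ to $H^{-1/2}(\Gamma_d)$, uniformly in $d$ in the collar. By the coarea formula and the trace theorem,
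\[
\Big|\int_\Omega\vartheta e^{-\varkappa s}\big(U(y)\cdot\nabla\phi_1\big)\phi_2\,dx\Big|\lesssim\delta\|\phi_1\|_{H^1}\|\phi_2\|_{H^1}.
\]
Apply this and its conjugate to $\widehat{aq}$ and $\widehat q^{\,*}$ at frequencies $\sigma$ and $\sigma\pm\omega$. With \eqref{compare} and \eqref{aX}, we obtain
\[
\delta^{-1}|(V\cdot\nabla q,\m q)|\lesssim a_0\cD^2 .
\]

\emph{Step 4: the vortex term.} We first record the consequence of \eqref{NR} that we need. Consider the compact set of pairs $(\sigma,\sigma')$ with
\begin{equation}\label{pairs}
|\sigma-\sigma'|=\omega,\qquad\min(\sigma,\sigma')\le\sigma_0,\qquad\max(\sigma,\sigma')\ge-\sigma_0 .
\end{equation}
Suppose both entries were in $\Sigma$. As $\sigma_0<\omega_1$, the smaller would be nonpositive and the larger nonnegative, giving $\omega=\omega_i+\omega_j$. So there is $c_*>0$ such that in every such pair one entry satisfies the hypotheses of Lemma \ref{lem:waves}(d). Since $\omega\notin\Sigma$, we may decrease $c_*$ so that these hypotheses also hold at $\sigma\pm\omega$ whenever $|\sigma|\le c_*$.

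The product $(\curl w\times v_0,\m w)$ is a sum of two integrals in $\lambda$, one for each sign in $\sigma'=\sigma\pm\omega$. Their integrands are
\[
\frac{\m(\sigma')}2\int_\Omega(\curl w_1\times U_\pm)\cdot w_2^*\,dx .
\]
Here $U_+=U$ and $U_-=U^*$, while $w_1$ is $\widehat{aw}$ at frequency $\sigma$ and $w_2$ is $\widehat w$ at frequency $\sigma'$. Since $U_\pm\times w_2^*\in H_0^1$, the spatial integral equals $\int\mathbb Pw_1\cdot\curl(U_\pm\times w_2^*)$. If $|\sigma|\ge c_*$, we use this form and apply Lemma \ref{lem:waves}(c) to $w_1$. If $|\sigma|\le c_*$, we use the first form and apply Lemma \ref{lem:waves}(d) to $w_2$. In both cases the spatial integral is $O(\delta D_{aX}D_X)$. Hence
\[
\delta^{-1}|(\curl w\times v_0,\m w)|\lesssim\cD(aX)\cD\lesssim a_0\cD^2 .
\]

\emph{Step 5: the acoustic term.} Let $J=\eps\partial_t\m$. This is a skew-symmetric multiplier with symbol $i\,\mathfrak j(\sigma)$, where $\mathfrak j(\sigma)=\sigma\m(\sigma)$. Since $\m w=0$ on $\Gamma$ and the second component of $HX$ is tangent to $\Gamma$,
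\[
(\cA(HX),\m X)=-(HX,\m\cA X)=(HX,JX)-\big(HX,\m(\eps\partial_t+\cA)X\big).
\]
By Lemma \ref{lem:waves}(b) and \eqref{mult}, the last term is $O(\delta a_0\cD^2)$.

Write $H=a(t)H_0$ with $H_0=H_+e^{i\omega\tau}+H_-e^{-i\omega\tau}$, where $H_\pm$ are smooth matrices depending only on $x$. Since $H$ is symmetric and $J$ is skew-symmetric,
\[
2(HX,JX)=([H,J]X,X)=([H_0,J]X,aX)+([a,J]H_0X,X).
\]
The function $\lambda\mapsto\mathfrak j(\eps\lambda)$ has Lipschitz constant $O(\eps)$. By Young's inequality, the norm of $[a,J]$ on $L^2$ is at most $C_0\eps\|\lambda\widehat a\|_{L^1}$. So the last term is at most $C\eps\|X\|^2\le C\delta^{3/2}\cD^2$, by \eqref{compare}. For the other term,
\[
|([H_0,J]X,aX)|\lesssim\sum_\pm\int|\mathfrak j(\sigma)-\mathfrak j(\sigma')|\,\|\widehat X(\lambda)\|_{L^2}\|\widehat{aX}(\lambda')\|_{L^2}\,d\lambda,\qquad\sigma'=\eps\lambda'=\sigma\pm\omega .
\]
The symbol $\mathfrak j$ is constant on $[\sigma_0,K]$ and on $[-K,-\sigma_0]$. This is the cancellation for which $\m$ was chosen, and it leaves only two regions.

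In the first region \eqref{pairs} holds. There $\m\simeq1$ and $|\mathfrak j|\le1$, and Lemma \ref{lem:waves}(d) applies to one of the two factors.

In the second region $|\sigma|,|\sigma'|\ge K/2$. There $|\mathfrak j(\sigma)-\mathfrak j(\sigma')|\le\omega/K\le\omega\m(\sigma)$. Lemma \ref{lem:waves}(a), applied to both factors, gains $K^{-2}=\delta$.

In both regions the integrand is $O\big(\delta\,\m(\sigma)D_X(\lambda)D_{aX}(\lambda')\big)$. By \eqref{compare} and \eqref{aX}, we conclude that
\[
\delta^{-1}|(\cA(HX),\m X)|\lesssim a_0\cD^2 .
\]

\emph{Step 6: conclusion.} Inserting Steps 3--5 in \eqref{energy} gives
\[
\gamma\|X\|_\m^2+\mu\|\nabla w\|_\m^2\le C_0a_0\cD^2+C\|X\|_\m\cD+C_0\eps^{-1}\cS_1(F)\|X\|_\m .
\]
Use $C\|X\|_\m\cD\le a_0\cD^2+C^2a_0^{-1}\|X\|_\m^2$ and \eqref{Dbound}. First choose $a_0$ so small that the term $\|\nabla w\|_\m^2$ on the right is absorbed. This choice involves only constants of type $C_0$. Then choose $\gamma$ large, and finally $\eps$ small. We obtain
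\[
\|X\|_\m+\|\nabla w\|_\m\le C\eps^{-1}\cS_1(F).
\]
Now \eqref{compare} gives \eqref{linear}, because $e^{\pm\gamma t}$ is bounded on $[0,T+1]$.
\end{proof}

\begin{remark}[The weight]
The weight $\m\simeq1/|\sigma|$ turns the energy into the wave action, and $J$ is a modified Hilbert transform in time. The Hilbert transform was used as a multiplier for parabolic problems by Kaplan \cite{Kap}. The threshold $K=\delta^{-1/2}$ is the frequency at which the viscous damping rate $K^2$ reaches the growth rate $\delta^{-1}$.
\end{remark}

\section{Uniform-in-$\eps$ estimate and proof of Theorem \ref{thm:uniform}}\label{sec:uniform}

We offset the polynomial loss in \eqref{linear} by the accuracy of the approximate solution, as is usual for boundary layers \cite{GG}. Take $N\ge20$, and let $X$ be the maximal smooth solution of \eqref{pert}. For $T_1\le T$ in its interval of existence, let $\cN=\cN(T_1)$ be the norm $\cN_3(X)$ on $(-\infty,T_1)$. This is a continuous function of $T_1$ that vanishes at $T_1=0$. Suppose that
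\begin{equation}\label{boot}
\cN(T_1)\le\eps^5 .
\end{equation}

In the variables $(t/\eps^2,x/\eps)$, the four-dimensional domain has the cone property uniformly in $\eps$ and $T_1$. The Sobolev embedding and product inequalities therefore give
\[
\|\phi\|_{L^\infty}\le C\eps^{-5/2}\|\phi\|_3,\qquad\|\phi\psi\|_3\le C\eps^{-5/2}\|\phi\|_3\|\psi\|_3,\qquad\theta_3(w)\le C\eps^{-3/2}\|w\|_4 .
\]
Note that $\|X\|_4\lesssim\cN$. By \eqref{boot}, $\rho$ stays close to $1$ and $\theta_3(u^{\rm a}+w)\le C\delta$. Each term of $Q$ is a product of two factors controlled by $\cN$ and a smooth function of $\rho^{\rm a}$ and $\eps q$. Only $w\cdot\nabla q$ loses a derivative in $\cS_3$. Hence, also using \eqref{residual},
\begin{equation}\label{nonlin}
\cS_1(Q)+\cS_3\big(Q+(w\cdot\nabla q,0)\big)\le C\eps^{-3/2}\cN^2,\qquad\cS_3(E)\le C\delta^{N-3}.
\end{equation}

Proposition \ref{prop:linear} now gives
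\begin{equation}\label{low}
\|X\|+\|\nabla w\|\le C\eps^{-2}\big(\eps^{-3/2}\cN^2+\delta^{N-3}\big).
\end{equation}
Next apply Proposition \ref{prop:acoustic} with $k=3$ and $b=u^{\rm a}+w$, so that the term $w\cdot\nabla q$ belongs to the left side. We have
\[
\|q(T_1)\|_{L^2(\Omega)}^2\le2\|q\|\|\partial_tq\|\le2\eps^{-1}\|q\|\,\cN .
\]
By \eqref{small}, \eqref{nonlin} and Young's inequality,
\begin{equation}\label{high}
\cN\le C\big(\eps^{-1}\|q\|+\|\nabla w\|+\eps^{-3/2}\cN^2+\delta^{N-3}\big).
\end{equation}
Combining \eqref{low} and \eqref{high}, we obtain
\[
\cN\le C\big(\eps^{-9/2}\cN^2+\delta^{N-9}\big).
\]
By \eqref{boot}, the first term on the right is absorbed for small $\eps$. Thus $\cN\le C\delta^{N-9}\le\frac12\eps^5$.

By continuity, this bound holds for every $T_1\le T$ in the interval of existence. It keeps $\rho$ close to $1$. For fixed $\eps$, it also bounds $X$ in $H^4$ of space and time, and hence in $L^\infty_tH^3(\Omega)$. So the solution exists up to time $T$, and
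\[
\|X\|_{L^\infty}\le C\eps^{-5/2}\delta^{N-9}=C\delta^{N-14}.
\]
To obtain \eqref{main-est} at a given order $N'\ge1$, take $N=\max(20,N'+14)$, and note that
\[
\eps^{-1}|\rho^N-\rho^{N'}|+|u^N-u^{N'}|\le C\delta^{N'} .
\]
This proves Theorem \ref{thm:uniform}.\qed

\section{Asymptotic limit and proof of Theorem \ref{thm:limit}}\label{sec:limit}

By \eqref{main-est} with $N=1$, uniformly on $[0,T]\times\Omega$,
\[
\rho=1+O(\delta),\qquad u=\delta^{-1}(v_0+\vartheta V_0)+v_1+\vartheta(V_1+W_1n)+O(\delta).
\]
For any profile $f$, the average of $f(t,t/\eps)$ over one period is $\overline f(t)+O(\eps)$. Since $\overline v_0$, $\overline V_0$ and $\overline W_1$ vanish and $\overline v_1=\su$,
\[
\langle u\rangle=\su+\vartheta\,\overline V_1(t,y,d/\delta)+O(\delta).
\]
The exponential decay of $\overline V_1$ gives \eqref{main-lim} and the rate in $L^2$. Finally, $|u|\le C\delta^{-1}$, and averaging over one period changes a test function by $O(\eps)$. Hence $u-\langle u\rangle\to0$ in the sense of distributions. This proves Theorem \ref{thm:limit}.\qed

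\section{Some remarks on the slip and the hypotheses}\label{sec:remarks}

\subsection{The no-slip condition is lost in the limit}

Consider a standing wave, so that $\Phi$ is real and
\[
u_R=-\frac{a^2}{8\omega}\big(\nabla_\Gamma|U|^2+4U\dv_\Gamma U\big).
\]
Suppose that $a(t)\ne0$ and that $u_R(t)$ vanishes on $\Gamma$. Taking the scalar product with $U$ gives $\dv_\Gamma(|U|^{1/2}U)=0$. Multiplying by $\Phi$ and integrating over $\Gamma$ gives $\int_\Gamma|U|^{5/2}=0$. So the limit flow slips unless the sound velocity vanishes on the whole wall. Every smooth real $\Phi$ with $\partial_n\Phi|_\Gamma=0$ arises from some $\varphi$ in \eqref{Helm}. Hence slip occurs in every container.

\subsection{What is not covered}

The bound on the amplitude is a bound on the Reynolds number of the wall layer. We expect that some such bound is needed, since flat Stokes layers are found numerically to be unstable at large Reynolds number \cite{BlB}. We have not determined the optimal threshold. We do not treat frequencies that violate \eqref{NR}, at which direct or parametric resonance can change the sound wave at leading order. Finally, the fluid is barotropic and starts from rest. Heat conduction would add a thermal layer and a correction to \eqref{slip}, and it is not considered here.

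\begin{thebibliography}{99}
\bibitem{AM} D. G. Andrews and M. E. McIntyre. On wave-action and its relatives. \emph{J. Fluid Mech.} 89 (1978), 647--664.
\bibitem{BB} J. S. Bach and H. Bruus. Theory of pressure acoustics with viscous boundary layers and streaming in curved elastic cavities. \emph{J. Acoust. Soc. Am.} 144 (2018), 766--784.
\bibitem{BlB} P. J. Blennerhassett and A. P. Bassom. The linear stability of flat Stokes layers. \emph{J. Fluid Mech.} 464 (2002), 393--410.
\bibitem{BG} F. P. Bretherton and C. J. R. Garrett. Wavetrains in inhomogeneous moving media. \emph{Proc. Roy. Soc. A} 302 (1968), 529--554.
\bibitem{CL} A. D. D. Craik and S. Leibovich. A rational model for Langmuir circulations. \emph{J. Fluid Mech.} 73 (1976), 401--426.
\bibitem{DGLM} B. Desjardins, E. Grenier, P.-L. Lions and N. Masmoudi. Incompressible limit for solutions of the isentropic Navier--Stokes equations with Dirichlet boundary conditions. \emph{J. Math. Pures Appl.} 78 (1999), 461--471.
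\bibitem{Eck} C. Eckart. Vortices and streams caused by sound waves. \emph{Phys. Rev.} 73 (1948), 68--76.
\bibitem{EG} A. Ern and J.-L. Guermond. Mollification in strongly Lipschitz domains with application to continuous and discrete de Rham complexes. \emph{Comput. Methods Appl. Math.} 16 (2016), 51--75.
\bibitem{Gal} G. P. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}. Second edition, Springer, 2011.
\bibitem{GG} E. Grenier and O. Gu\`es. Boundary layers for viscous perturbations of noncharacteristic quasilinear hyperbolic problems. \emph{J. Differential Equations} 143 (1998), 110--146.
\bibitem{GJJO} X. Gu, S. Jiang, Q. Ju and Y. Ou. Low Mach number limit of the full Navier--Stokes equations with no-slip boundary conditions and large temperature variations. arXiv:2610.06567.
\bibitem{JM} N. Jiang and N. Masmoudi. On the construction of boundary layers in the incompressible limit with boundary. \emph{J. Math. Pures Appl.} 103 (2015), 269--290.
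\bibitem{Kap} S. Kaplan. Abstract boundary value problems for linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1966), 395--419.
\bibitem{KM} S. Klainerman and A. Majda. Singular limits of quasilinear hyperbolic systems with large parameters and the incompressible limit of compressible fluids. \emph{Comm. Pure Appl. Math.} 34 (1981), 481--524.
\bibitem{Lig} J. Lighthill. Acoustic streaming. \emph{J. Sound Vib.} 61 (1978), 391--418.
\bibitem{LL} Q. Lin and X. Liu. Rigorous justification of the hydrostatic-incompressible approximation for weakly stratified isothermal flow. arXiv:2607.27477.
\bibitem{LM} P.-L. Lions and N. Masmoudi. Incompressible limit for a viscous compressible fluid. \emph{J. Math. Pures Appl.} 77 (1998), 585--627.
\bibitem{MRS} N. Masmoudi, F. Rousset and C. Sun. Uniform regularity for the compressible Navier--Stokes system with low Mach number in bounded domains. arXiv:2106.06077.
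\bibitem{MSWZ} N. Masmoudi, C. Sun, C. Wang and Z. Zhang. Incompressible and vanishing vertical viscosity limit for the compressible Navier--Stokes system with Dirichlet boundary conditions. arXiv:2501.05063.
\bibitem{MN} A. Matsumura and T. Nishida. Initial boundary value problems for the equations of motion of compressible viscous and heat-conductive fluids. \emph{Comm. Math. Phys.} 89 (1983), 445--464.
\bibitem{Nyb} W. L. Nyborg. Acoustic streaming near a boundary. \emph{J. Acoust. Soc. Am.} 30 (1958), 329--339.
\bibitem{OW} Y. Ou and P. Wang. The anelastic approximation and convergence rate for the compressible Navier--Stokes equations with ill-prepared data in bounded domains. arXiv:2611.02831.
\bibitem{Ray} Lord Rayleigh. On the circulation of air observed in Kundt's tubes, and on some allied acoustical problems. \emph{Phil. Trans. Roy. Soc. London} 175 (1884), 1--21.
\bibitem{Ril} N. Riley. Steady streaming. \emph{Annu. Rev. Fluid Mech.} 33 (2001), 43--65.
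\bibitem{Sch} S. Schochet. Fast singular limits of hyperbolic PDEs. \emph{J. Differential Equations} 114 (1994), 476--512.
\bibitem{See} R. T. Seeley. Extension of $C^\infty$ functions defined in a half space. \emph{Proc. Amer. Math. Soc.} 15 (1964), 625--626.
\bibitem{Stu} J. T. Stuart. Double boundary layers in oscillatory viscous flow. \emph{J. Fluid Mech.} 24 (1966), 673--687.
\bibitem{Tem} R. Temam. Behaviour at time $t=0$ of the solutions of semi-linear evolution equations. \emph{J. Differential Equations} 43 (1982), 73--92.
\bibitem{Uk} S. Ukai. The incompressible limit and the initial layer of the compressible Euler equation. \emph{J. Math. Kyoto Univ.} 26 (1986), 323--331.
\bibitem{Val} A. Valli. Periodic and stationary solutions for compressible Navier--Stokes equations via a stability method. \emph{Ann. Scuola Norm. Sup. Pisa} 10 (1983), 607--647.
\bibitem{VB} J. Vanneste and O. B\"uhler. Streaming by leaky surface acoustic waves. \emph{Proc. Roy. Soc. A} 467 (2011), 1779--1800.
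\end{thebibliography}

\end{document}
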